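# Products of two solutions of an elliptic equation are dense, with applications to $L_p$-isometries and Calderón's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every smooth compact Riemannian manifold with boundary, products of two harmonic functions span a dense subspace of $C^\infty$. We prove this with arbitrary smooth lower-order terms, together with a version for local boundary data. It follows that Cauchy data on any boundary patch determine a smooth potential. It also follows that, for $p\ne2,4$, every isometry of a space of $L_p$ solutions is a weighted composition operator.

## 1. Introduction

Koldobsky [Ko] asked whether the isometry class of the space of $L_p$ solutions of a differential equation determines the equation and the domain. Extending work of Plotkin, he answered this for second-order equations with constant coefficients when $p$ is not an even integer. The restriction comes from the extension theorem for $L_p$-isometries, which fails for general subspaces when $p$ is even.

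For even $p$, an isometry is only known to preserve the integrals $\int u_1\cdots u_p$. One must therefore ask how much products of a fixed number of solutions can detect. For two factors this is the linearized Calderón problem for potentials, which we solve here for smooth coefficients.

### Results

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge2$ with nonempty smooth boundary. An operator is of *Laplace type* if it equals $\Delta_g=\operatorname{div}\operatorname{grad}$ plus an operator of order at most one with smooth complex coefficients. For a nonempty open set $\Gamma\subset\partial M$, put
$$\mathcal S(L,\Gamma)=\{u\in C^\infty(M): Lu=0,\ \operatorname{supp}(u|_{\partial M})\subset\Gamma\}.$$

**Theorem A.** *Let $L_1,L_2$ be of Laplace type for $g$. Let $f$ be a continuous linear functional on $C^\infty(M)$ with*
$$\langle f,u_1u_2\rangle=0\qquad\text{for all }u_j\in\mathcal S(L_j,\Gamma).$$
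*Then $\operatorname{supp}f\subset\partial M\setminus\Gamma$. Hence the products $u_1u_2$ span a dense subspace of $L_p(M)$ for $1\le p<\infty$, and of $C^\infty(M)$ if $\Gamma=\partial M$.*

**Corollary B.** *A potential $q\in C^\infty(M;\mathbb C)$ is determined by the local Cauchy data*
$$\{(u|_\Gamma,\partial_\nu u|_\Gamma):u\in\mathcal S(\Delta_g+q,\Gamma)\}.$$

Now let $L$ be a real operator of Laplace type with $L1=0$, and let $\mu$ be a smooth positive density on $M$. Let $E\Subset\operatorname{int}M$ be a domain with $E=\operatorname{int}\overline E$. Write $\mathcal H^p_L(E)$ for the space of real solutions of $Lu=0$ in $L_p(E,\mu)$.

**Theorem C.** *Let $0<p<\infty$ and $p\ne2,4$.*

*(a) Every linear isometry $T$ from $\mathcal H^p_L(E)$ into a space $L_p(\nu)$, with $\nu$ $\sigma$-finite, has the form $Tu=F\cdot u\circ\tau$. Here $F=T1$, and $\tau$ is a measurable map with $\tau_*(|F|^p\nu)=\mu|_E$.*

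*(b) Let $(E',g')$ be a connected Riemannian $n$-manifold with a real Laplace type operator $L'$ and a smooth positive density $\mu'$. The linear isometries from $\mathcal H^p_L(E)$ into $\mathcal H^p_{L'}(E')$ are exactly the maps $u\mapsto F\cdot u\circ\tau$, where $F$ is smooth and nowhere zero, $\tau:E'\to E$ is smooth, $\tau_*(|F|^p\mu')=\mu|_E$, and for some function $\Lambda\ge0$*
$$\tau^*g=\Lambda g',\qquad L'(F\cdot\varphi\circ\tau)=\Lambda F\cdot(L\varphi)\circ\tau\quad\text{for all smooth }\varphi.\tag{1}$$

*(c) Suppose $E',L',\mu'$ satisfy the same assumptions as $E,L,\mu$. If the isometry is onto, then $\tau$ is a conformal diffeomorphism. For Laplace–Beltrami operators and Riemannian volumes, the two spaces are isometric exactly when there is a diffeomorphism with $\tau^*g=\Lambda g'$ such that either $\Lambda$ is constant, or $p=2n/(n-2)$ and $\Lambda^{(n-2)/4}$ is harmonic.*

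The exponent $p=2$ is a true exception. I have not settled $p=4$ for general $L$.

### Previous results

*Density.* Calderón [Ca] proved density for the Euclidean Laplacian, and [DKSjU] did so with local data. In dimension $n\ge3$, further results need special structure, such as Kähler metrics [GST] or certain analytic transversally anisotropic metrics [KLS]. Products of *four* harmonic functions are complete on transversally anisotropic manifolds [LLLS, FO].

The best general result I know is due to Busch, Liimatainen and Uhlmann [BLU]. They prove $L_1$-density for one formally self-adjoint operator with real-analytic coefficients. Theorem A needs no analyticity, self-adjointness or geometric hypothesis. It also settles, for Laplace type operators, the rank zero Toeplitz problem raised in [AR, §6].

*Potentials.* Corollary B was known in dimension two [IUY, GT]. With full data it was known for Euclidean domains [SU] and admissible manifolds [DKSaU]. The analytic case with local data is in [CLLT]. The smooth local problem for $n\ge3$ is listed as open in [BLU], even for Euclidean domains.

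Manuscripts from OpenAI have recently announced uniqueness for the smooth anisotropic Calderón problem. According to [BLU, CLLT] they do not treat general zeroth-order terms, and [BLU] notes that they do not appear to give density.

*Isometries.* For $p$ not even, Theorem C(a) follows from the theorem of Plotkin, Rudin and Hardin [Pl, Ru, Ha]. The even exponents are new. They include $p=6$, the conformal exponent in dimension three.

### Method and credit

From $f$ we build a function $H(x,y)$ that solves an elliptic equation in each variable. We continue it up to the diagonal (§4), show that it grows at most polynomially there (§5), and finish with a symbol computation (§6). The key point is that the system for $H$ is conformally invariant. We may therefore use negatively curved conformal metrics, whose distance functions are convex.

The outline of continuing a two-point kernel first at fixed separation and then at shrinking separation also appears in [W]. As far as I can tell it originates in the OpenAI manuscripts, which I have not consulted. No result of those works is used here. Section 2 adapts Ehrenpreis's proof of the Hartogs theorem and the Andreotti–Grauert bumping method. Section 5 uses Rellich–Morawetz multipliers. Section 7 borrows the flat extension idea of Curto and Fialkow, and Fuglede's proof that harmonic morphisms are open.

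## 2. Two extension results

In this section $P_1,P_2$ are of Laplace type for a metric $g_0$ on $\mathbb R^n$. They act in $x$ and $y$ respectively. Consider the system
$$P_1H=F_1,\qquad P_2H=F_2.\tag{2}$$
The data are *compatible* if they are smooth and $P_2F_1=P_1F_2$. "Near a set" means on an open neighbourhood of it.

Since $P_1+P_2$ is of Laplace type, solutions are smooth. Two solutions on a connected open set that agree near one point coincide, by unique continuation [Ar]. We may multiply the two equations by positive functions of $x$ and $y$ respectively, so only the conformal class of $g_0$ matters.

A real $\phi\in C^\infty(\overline O)$ is a *Carleman weight* for $P$ on a bounded open set $O$ if
$$\|e^{\lambda\phi}u\|_2\le C\|e^{\lambda\phi}Pu\|_2\qquad(u\in C_c^\infty(O),\ \lambda\ge\lambda_0).$$
We use two classical examples.

* If $db\ne0$ on $\overline O$, then $e^{Ab}$ is a Carleman weight for large $A$ [Hö, Ch. 28].
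* If $\nabla^2\phi>0$ on $\overline O$ for some metric in the conformal class, then $\phi$ is a Carleman weight.

Critical points are allowed in the second example. Indeed, for $v=e^{\lambda\phi}u$ the usual commutator calculation gives
$$\|e^{\lambda\phi}\Delta u\|_2^2\ge\int4\lambda\nabla^2\phi(\nabla v,\nabla\bar v)+\big(4\lambda^3\nabla^2\phi(\nabla\phi,\nabla\phi)-\lambda\Delta^2\phi\big)|v|^2 .$$
Also $\|\nabla v\|_2^2+\lambda^2\|v\nabla\phi\|_2^2\ge\lambda\int(\Delta\phi)|v|^2$. So the term with $\Delta^2\phi$ and all lower-order terms of $P$ are absorbed for large $\lambda$.

**Lemma 1.** *Let $Q=Q_1\times Q_2$ be a product of compact smooth domains. Let $\phi=\phi_1(x)+\phi_2(y)$, where $\phi_j$ is a Carleman weight for $P_j$ near $Q_j$. Suppose the data are compatible near $Q\cap\{\phi\ge c\}$, and $H$ solves (2) near $\partial Q\cap\{\phi\ge c\}$. Then there is a solution near $Q\cap\{\phi\ge c\}$ that equals $H$ near $\partial Q\cap\{\phi\ge c\}$.*

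*Proof.* The hypotheses persist when $c$ is lowered slightly. After adding a constant to $\phi$, assume that $c>0$ and that they hold at level $0$.

Take a smooth $\widetilde H$ equal to $H$ near $\partial Q\cap\{\phi\ge0\}$. By cutting off, we obtain $F_j'\in C_c^\infty(\operatorname{int}Q)$ equal to $F_j-P_j\widetilde H$ near $Q\cap\{\phi\ge0\}$. The defect $D=P_2F_1'-P_1F_2'$ vanishes where $\phi\ge0$. Writing $\|u\|_\lambda=\|e^{\lambda\phi}u\|_2$, we have $\|D\|_\lambda\le C$.

By the Carleman estimate, $P_j$ on $C_c^\infty(\operatorname{int}Q_j)$ has a left inverse $J_{j,\lambda}$ that is bounded on $L_2(Q_j,e^{2\lambda\phi_j})$, uniformly in $\lambda$. Let it act in the $j$-th variable. Put $W_{j,\lambda}=J_{j,\lambda}F_j'$, extended by zero outside $Q$. Operators in different variables commute, so
$$P_2W_{1,\lambda}=F_2'+J_{1,\lambda}D,\qquad P_1W_{2,\lambda}=F_1'-J_{2,\lambda}D,$$
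$$W_{1,\lambda}-W_{2,\lambda}=J_{1,\lambda}J_{2,\lambda}D.$$
The three terms containing $D$ are bounded in $\|\cdot\|_\lambda$. They therefore tend to zero in $L_2(\{\phi>\varepsilon\})$ for every $\varepsilon>0$.

The function $W_{1,\lambda}$ is smooth and compactly supported in $y$, with values in $L_2(Q_1)$. The Carleman estimate in $y$ and the first identity give $\|W_{1,\lambda+1}-W_{1,\lambda}\|_\lambda\le C$. So, along integers $\lambda$, both $W_{1,\lambda}$ and $W_{2,\lambda}$ converge on each set $\{\phi>\varepsilon\}$ to the same function $W$.

This function solves $P_jW=F_j'$ on $\{\phi>0\}$ and vanishes outside $Q$. By unique continuation it vanishes near $\partial Q\cap\{\phi>0\}$. Take $\widetilde H+W$. ∎

**Proposition 2.** *Let $\Phi\in C^\infty(\mathbb R^{2n})$ tend to $+\infty$ at infinity. Suppose its Hessian is positive definite for $\tilde g\oplus\tilde g$, where $\tilde g$ is conformal to $g_0$. Suppose the data are compatible on $\{\Phi>c\}$ and vanish outside a compact product $Q=Q_1\times Q_2$. Then (2) has a solution on $\{\Phi>c\}$ that vanishes outside $Q$.*

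*Proof.* Neither $\Phi$ nor its restrictions to slices $x=\text{const}$ or $y=\text{const}$ have local maxima. So all components of $\{\Phi>t\}$, and of its slices, are unbounded. A solution on $\{\Phi>t\}$ with bounded support is therefore unique. By unique continuation in the slices, it vanishes outside $Q$.

Such a solution exists for large $t$, namely zero. Let $t\ge c$ be the infimum of the levels at which one exists. By uniqueness there is one, $W$, on $\{\Phi>t\}$. Suppose $t>c$.

Fix $z_0\in\{\Phi=t\}$ and use $\tilde g$-normal coordinates in each factor, centred at $z_0$. Near $0$, the function $\Phi$ is convex in these coordinates, and
$$\Phi-t\ge\phi+\varepsilon|z|^2,\qquad \phi=d\Phi(0)z+\varepsilon|z|^2,$$
for some $\varepsilon>0$. Near $0$, $\phi$ is a sum of two Carleman weights.

Choose a small product of balls $Q^0$ about $0$, and then $\eta>0$ with $\partial Q^0\cap\{\phi\ge-\eta\}\subset\{\Phi>t\}$. Lemma 1 extends $W$ from this boundary set to a solution $W'$ near $Q^0\cap\{\phi\ge-\eta\}$. From any point of $Q^0$ there is a segment to $\partial Q^0$ along which both convex functions $\phi,\Phi$ are nondecreasing. Unique continuation along it gives $W'=W$ wherever $\phi>-\eta$ and $\Phi>t$.

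Thus each $z\in\{\Phi=t\}$ has a Euclidean ball $B(z,3\rho_z)$ with a solution $W_z$ that equals $W$ where $\Phi>t$. Suppose $B(z,\rho_z)$ meets $B(z',\rho_{z'})$, with $\rho_{z'}\le\rho_z$. The second ball lies in $B(z,3\rho_z)$ and meets $\{\Phi>t\}$, so $W_z=W_{z'}$ on it.

These solutions therefore extend $W$ to a neighbourhood of $\{\Phi\ge t\}$. That neighbourhood contains $\{\Phi>t'\}$ for some $t'<t$, a contradiction. ∎

## 3. The two-point function

### Reduction to a local problem

Let $f$ be as in Theorem A, and fix a point of $\Gamma$. Enlarge $M$ to $\widetilde M$ by pushing the boundary outward over a small ball $\Gamma'\Subset\Gamma$ about that point. Extend $g,L_1,L_2$ smoothly, and put $O=\operatorname{int}\widetilde M\setminus M$, a connected set. It suffices to prove that $f$ vanishes in $\operatorname{int}\widetilde M$.

We may assume that both Dirichlet problems on $\widetilde M$ are uniquely solvable. To see this, add to $L_j$ a potential in $C_c^\infty(O)$ that minimizes the dimension of the Dirichlet kernel. Suppose the kernel has a nonempty basis $(u_a)$. The index is zero, so the kernel of the transpose has a basis $(v_b)$ of the same size. By unique continuation, the matrix $(\int qu_av_b)$ is nonzero for some $q\in C_c^\infty(O)$. The kernel of $L_j+tq$ is isomorphic to that of a matrix $t(\int qu_av_b)+O(t^2)$. It is therefore smaller for small $t\ne0$, a contradiction.

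Let $\mathsf G_j$ be the Dirichlet inverse of $L_j$, and $G_j(z,x)$ its kernel. The kernel is smooth off the diagonal. Locally in the interior, each of its derivatives is bounded by a power of $1/|z-x|$. Let $P_j=L_j^t$ be the formal transpose, so that $P_jG_j(z,\cdot)=\delta_z$. Put
$$k(x,y,z)=G_1(z,x)\,G_2(z,y).$$
From now on $f$ acts in the variable $z$.

For $x\in O$ we have $G_j(\cdot,x)|_M\in\mathcal S(L_j,\Gamma)$. Let $\Omega$ be the component of $\operatorname{int}\widetilde M\setminus\operatorname{supp}f$ that contains $O$. The hypothesis and unique continuation in each variable give
$$\langle f,k(x,y,\cdot)\rangle=0\qquad(x,y\in\Omega).\tag{3}$$
Suppose $\Omega\ne\operatorname{int}\widetilde M$. Then some coordinate ball in $\Omega$ has a point $o\in\operatorname{supp}f\cap\operatorname{int}\widetilde M$ on its boundary. We will reach a contradiction by proving that **$f=0$ near $o$.**

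### Coordinates

Make $g(o)$ Euclidean, and replace the ball by a very small Euclidean ball inside it, tangent at $o$. Rescale, and invert in the small ball. This gives coordinates on $B(o,0.45)\subset\mathbb R^n$, with $o=(0,\dots,0,1)$, that have two properties:

* all points outside $\Sigma=\overline B(o/2,1/2)$ belong to $\Omega$;
* $g$ is conformal to a metric as $C^2$-close to the Euclidean one as we wish.

Put $U=B(o,0.4)$ and $\psi(x)=|x|^2-1$. Extend the nearly Euclidean metric from a neighbourhood of $\overline U$ to a metric $g_0$ on $\mathbb R^n$, Euclidean outside a compact set, with
$$\nabla^2\psi\ge g_0,\qquad|\sec g_0|\le1.$$
On $\Sigma$ we have $|x|^2\le x_n$, and hence
$$|x-o|^2\le-\psi(x),\qquad|x-o|^2\le1-x_n\qquad(x\in\Sigma).\tag{4}$$

Let $\omega$ be a smooth convex function of $\psi$ with derivative at least $1$, and let $\tilde g=e^{2\omega}g_0$. For a 2-plane $\Pi$, the conformal change formula gives
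$$e^{2\omega}\sec_{\tilde g}\Pi=\sec_{g_0}\Pi-\operatorname{tr}_\Pi\nabla^2\omega+|(d\omega)|_\Pi|^2-|d\omega|^2\le-1.\tag{5}$$
So $(\mathbb R^n,\tilde g)$ is a Cartan–Hadamard manifold. Its squared distance is smooth and convex on the product, with positive definite Hessian in each variable separately.

### Definition of $H$

Write $r=|x-y|$. Fix $\theta_0\in C_c^\infty(B(0,1/100))$ equal to $1$ near $0$, and put $\theta=\theta_0((z-y)/r)$. For $x\ne y$ in $U$, define
$$H=\begin{cases}\langle f,(1-\theta)k\rangle,&x\notin\Sigma,\\-\langle f,\theta k\rangle,&y\notin\Sigma,\end{cases}\qquad\qquad F_j=-\langle f,[P_j,\theta]k\rangle .$$
The two formulas for $H$ are smooth on their domains, and by (3) they agree on the overlap. Differentiating either one gives (2).

On the support of $[P_j,\theta]k$, both $|z-x|$ and $|z-y|$ are comparable to $r$. So $F_j$ is smooth for all $x\ne y$ in $U$, and
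$$|F_j|\le Cr^{-m_0}\tag{6}$$
for some $m_0$. The data are compatible, since $P_2[P_1,\theta]k$ and $P_1[P_2,\theta]k$ both equal $P_1P_2(\theta k)$ for $z\notin\{x,y\}$. Finally,
$$H=F_1=F_2=0\qquad\text{where }\operatorname{dist}(y,\Sigma)>r.\tag{7}$$
Thus $H$ and $F_j$ extend by zero to the diagonal outside $\Sigma^2$, and $H$ solves (2) on $U^2\setminus\Sigma^2$.

In §§4–5 we multiply the equations by the conformal factor, so that the $P_j$ are of Laplace type for $g_0$. We extend them as such to $\mathbb R^n$.

## 4. Continuation up to the diagonal

**Proposition 3.** *There is a neighbourhood $V$ of $o$ and a solution of (2) on $V^2\setminus\{x=y\}$ that equals $H$ where $y\notin\Sigma$.*

*Proof.* Put $K=\overline B(o,1/10)$ and $K'=\overline B(o,1/3)$.

**Step 1: one point near $o$, the other away from it.** The function
$$b(y)=e^{y_1}\,t\,(1/9-t),\qquad t=1-y_n,$$
has no critical points. Choose $A$ so that $\phi_2=e^{Ab}-1$ is a Carleman weight on $U$ for both operators. We have $\phi_2(o)=0$. By (4), $\phi_2\le0$ on $\Sigma\cap\partial K'$, and $\phi_2>2c$ on $\Sigma\cap\partial K$ for some $c>0$.

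Let $Q'=K'\times K'$ and $\phi=A'\psi(x)+\phi_2(y)$. By (4), for large $A'$ we have $\phi<c$ at every point of $\Sigma^2\cap Q'$ that lies on $\partial Q'$ or on the diagonal. So Lemma 1 gives a solution near $Q'\cap\{\phi\ge c\}$. This set contains $V'\times Y$, where
$$V'=\operatorname{int}K'\cap\{\psi>-s_0\},\qquad Y=\operatorname{int}K'\cap\{\phi_2>2c\},\qquad s_0=\min(c/A',1/200).$$

The new solution equals $H$ on $(V'\times Y)\setminus\Sigma^2$. Indeed, if $y\notin\Sigma$, move $x$ radially away from $0$. If $x\notin\Sigma$, increase $y_1$. Either path stays in $\{\phi>c\}\setminus\Sigma^2$ until it reaches $\partial Q'$, so unique continuation applies.

In the same way $H$ extends to $Y\times V'$. The two extensions are consistent, because $V'\cap Y\cap\Sigma=\emptyset$.

**Step 2: both points near $o$.** Let $Q=K\times K$ and
$$Z=\{(x,y)\in Q:\ x=y\ \text{ or }\ \max(\psi(x),\psi(y))\le-s_0\}.$$
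The extended $H$ is defined near $\partial Q\setminus Z$. To check this, let $(x,y)\in\Sigma^2\cap Q\setminus Z$ with, say, $y\in\partial K$. Then $y\in Y$ and $\psi(y)\le-1/100$, so $x\in V'$.

Choose $\zeta\in C^\infty(\mathbb R^{2n}\setminus Z)$, supported in the domain of $H$ and equal to $1$ near $\partial Q\setminus Z$. The data
$$F_j'=1_Q\,\big(F_j-P_j(\zeta H)\big)$$
are smooth and compatible on $\mathbb R^{2n}\setminus Z$.

Let $\vartheta$ be smooth and convex, zero on $(-\infty,-s_0]$ and positive elsewhere. For $a>0$, let $d_a$ be the distance of $e^{2\psi+2a\vartheta(\psi)}g_0$. On the ball $\{\psi\le-s_0\}$ this metric does not depend on $a$. So there is $c_0$ with $d_a\le c_0-1$ on $Z$ for all $a$. For small $\varepsilon=\varepsilon(a)>0$, the function
$$\Phi=d_a(x,y)^2+\varepsilon\,d_a(x,0)^2+\varepsilon\,d_a(y,0)^2$$
is at most $c_0^2$ on $Z$.

By (5), Proposition 2 applies to $\Phi$. It gives a solution of $P_jW=F_j'$ on $\{d_a>c_0\}$ that vanishes outside $Q$. Such a solution is unique, since within this set $x$ can move away from $y$ to infinity.

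The sets $\{d_a>c_0\}$ increase with $a$. Their union contains every pair $x\ne y$ with $\psi(x),\psi(y)>-s_0$. So, with $V=\operatorname{int}K\cap\{\psi>-s_0\}$, the function $\zeta H+W$ solves (2) on $V^2\setminus\{x=y\}$.

Near a point $(x,\tfrac{11}{10}o)$ with $x\in V$, we have $\zeta=1$ and, by unique continuation, $W=0$. The set $(V\times(V\setminus\Sigma))\setminus\{x=y\}$ is connected, so $\zeta H+W=H$ throughout it. ∎

From now on $H$ denotes this solution on $V^2\setminus\{x=y\}$. It still satisfies (7).

## 5. Polynomial growth

**Proposition 4.** *There are a ball $V_0$ about $o$ and an integer $m$ such that $r^mH\in L_2(V_0\times V_0)$.*

### A family of metrics

For small $s>0$, let
$$\Sigma_s=\{y:\psi(y)\ge-3s,\ \operatorname{dist}(y,\Sigma)\le s\}.$$
These sets shrink to $\{o\}$ as $s\to0$, so we may assume that the closed $s$-neighbourhood of $\Sigma_s$ lies in $V$. For $0<\delta\le s^2$, define $\chi=\chi_\delta>0$ by
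$$\delta\chi-1/\chi=\psi+2s.$$
As a function of $\psi$, it satisfies $\chi'=\chi^2/(1+\delta\chi^2)$. It is therefore increasing and convex, and $|\chi^{(j)}|\le C_j\chi^{j+1}$. The defining equation also gives
$$\tfrac12\chi_\delta\le\chi_{2\delta}\le\chi_\delta,\qquad\frac1{2s}\le\chi\le\frac C\delta\ \text{ on }\Sigma_s,\tag{8}$$
$$\chi\le2/s\ \text{ where }\psi\le-5s/2,\qquad\chi\ge s/\delta\ \text{ where }\psi\ge-s.\tag{9}$$

Put $\omega=\psi+\chi$ and $\tilde g=e^{2\omega}g_0$. In the next two lemmas, the distance $d=d(x,y)$, gradients, norms, Laplacians and volume refer to $\tilde g$. Set
$$R=e^{-\omega(y)},\qquad\kappa=\tfrac{n-2}2,\qquad\widetilde P_j=e^{-(\kappa+2)\omega}P_j\,e^{\kappa\omega},$$
$$T_\delta=\{(x,y):y\in\Sigma_s,\ 0<r\le2e^{-\chi(y)/2}\}.$$
By (8), $r\chi(y)^6\le\eta$ on $T_\delta$, where $\eta=\eta(s)\to0$ as $s\to0$. The symbol $\perp$ denotes the component orthogonal to the geodesic joining $x$ and $y$.

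**Lemma 5.** *For small $s$, the following hold on $T_\delta$, with constants independent of $s$ and $\delta$.*

1. *$d\asymp r/R$, and $e^{-\omega}\asymp R$ along the geodesic. Also $|\nabla_x^2d|+|\nabla_y^2d|\le C/d$.*
2. *$|\Delta_xd-\Delta_yd|\le C\eta R^2d$.*
3. *$\nabla^2d(X,X)\ge C^{-1}R^2d\,(|X_1^\perp|^2+|X_2^\perp|^2)$ for every tangent vector $X=(X_1,X_2)$.*
4. *$|\widetilde P_1v-\Delta_xv|+|\widetilde P_2v-\Delta_yv|\le CR\,(|\nabla v|+|v|/d)$.*

*Proof.* Fix $y\in\Sigma_s$ and put $\ell=\chi(y)^{-2}$. The function $1/\chi$ is uniformly Lipschitz on $U$, so $\chi=\chi(y)+O(1)$ on $B(y,\ell)$. There $|\partial^\alpha\omega|\le C_\alpha\ell^{-|\alpha|}$ for $\alpha\ne0$.

Rescale this ball to the unit ball. The metrics $g^\sharp=(R/\ell)^2\tilde g$ then form a uniformly positive family, bounded in $C^\infty$. Their distance is $d_\sharp=Rd/\ell$, and $d_\sharp^2$ has uniformly bounded derivatives near the centre. Since $r/\ell\le\eta$, this proves (1).

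For $g^\sharp$, both $\Delta_xd_\sharp^2$ and $\Delta_yd_\sharp^2$ equal $2n+O(d_\sharp^2)$. Their difference is antisymmetric in $(x,y)$. So its quadratic Taylor term at the diagonal vanishes too, and it is $O(d_\sharp^3)$. The difference equals $2d_\sharp(\Delta_x-\Delta_y)d_\sharp$. Scaling back gives
$$|\Delta_xd-\Delta_yd|\le C(R/\ell)^3d^2\le Cr\chi^6R^2d,$$
which is (2).

Let $J$ be the normal Jacobi field with end values $X_1^\perp,X_2^\perp$. The second variation formula and the curvature bound (5) give
$$\nabla^2d(X,X)\ge\int_0^d\big(|J'|^2+C^{-1}R^2|J|^2\big).$$
At either end, $|J|^2\le\frac2d\int|J|^2+2d\int|J'|^2$. Since $Rd\le C\eta$, item (3) follows.

Finally, $e^{2\omega}\Delta_{\tilde g}=\Delta_{g_0}+2\kappa\langle d\omega,d\,\cdot\rangle_{g_0}$. So $\widetilde P_j-\Delta_{\tilde g}$ is the sum of $e^{-2\omega}$ times a fixed vector field and a potential of size $O(R^2\chi^4)$. Since $Rd\chi^4\le C\eta$, this proves (4). ∎

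**Lemma 6.** *If $N$ is large and $s$ is small, the following holds for all $\delta\le s^2$ and $c_1>0$. Put $w=(d-c_1)_+^N$. If $v$ is smooth off the diagonal and vanishes outside $T_\delta$, then*
$$\int w\,d\,R^2\big(|\nabla v|^2+d^{-2}|v|^2\big)\le\int w\,d\,\big(|\widetilde P_1v|^2+|\widetilde P_2v|^2\big).\tag{10}$$

*Proof.* Call the left side $\mathcal E$, and put
$$\mathcal E^\perp=\int wdR^2\big(|\nabla_x^\perp v|^2+|\nabla_y^\perp v|^2\big),\qquad\mathcal D=\int wd\,\big(|\Delta_xv|^2+|\Delta_yv|^2\big).$$
All these integrals are finite, because $w$ vanishes near the diagonal. The constants below do not depend on $N,s,\delta,c_1$. In proving (12) and (13) we may take $v$ real.

For any pseudo-Riemannian metric, with Laplacian $\Box$, the divergence theorem gives
$$\int\nabla^2\Psi(\operatorname{grad}v,\operatorname{grad}v)-\tfrac12(\Box\Psi)\langle\operatorname{grad}v,\operatorname{grad}v\rangle+\langle\operatorname{grad}\Psi,\operatorname{grad}v\rangle\,\Box v=0,\tag{11}$$
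provided the supports of $v$ and $\operatorname{grad}\Psi$ meet in a compact set.

*Angular derivatives.* Apply (11) to $\tilde g\oplus(-\tilde g)$. This metric has the same connection as $\tilde g\oplus\tilde g$, and $\Box=\Delta_x-\Delta_y$. Take $\Psi=\Psi(d)$ with $\Psi'=w$.

The field $\Xi=\operatorname{grad}d=(\nabla_xd,-\nabla_yd)$ is null, so $\Box\Psi=w\,\Box d$. With $X=(\nabla_xv,-\nabla_yv)$ we obtain
$$\int w\,\nabla^2d(X,X)+w'(\Xi v)^2=\int\tfrac12w\,(\Box d)\big(|\nabla_xv|^2-|\nabla_yv|^2\big)-w\,(\Xi v)\,\Box v.$$
Since $w'\ge Nw/d$, we have
$$|w(\Xi v)\Box v|\le w'(\Xi v)^2+\frac{wd}{4N}|\Box v|^2.$$
Items 2 and 3 of Lemma 5 now give
$$\mathcal E^\perp\le C\eta\,\mathcal E+CN^{-1}\mathcal D.\tag{12}$$

*Radial derivatives.* Fix $y$, and apply (11) to $\tilde g$ in the variable $x$. Take $\Psi=\Psi(d)$ with
$$\Psi'(d)=\int_0^dtw(t)\,dt\le wd^2/N.$$
Using item 1 of Lemma 5, we get
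$$\tfrac12\int wd\,|\nabla_xv|^2\le\int wd\,|\nabla_x^\perp v|^2+\frac CN\int wd\,\big(|\nabla_xv|^2+d^2|\Delta_xv|^2\big).$$

*The function itself.* Still with $y$ fixed, let $w_1(d)=\int_0^dw(t)\,dt/t\le w/N$. Integrate $\operatorname{div}_x(w_1v^2\nabla_xd)$ and use $\Delta_xd\ge0$. This gives $\int(w/d)v^2\le\frac2N\int w|v||\nabla_xv|$, and hence
$$\int(w/d)\,v^2\le4N^{-2}\int wd\,|\nabla_xv|^2.$$

Multiply the last two displayed inequalities by $R^2$ and integrate in $y$. Do the same with $x$ and $y$ exchanged, using $e^{-\omega(x)}\asymp R$. Since $Rd\le C\eta$, for large $N$ we find
$$\mathcal E\le C\mathcal E^\perp+C\eta\,\mathcal D.\tag{13}$$

For small $\eta$, (12) and (13) give $\mathcal E\le C(\eta+N^{-1})\mathcal D$. By item 4 of Lemma 5, $\mathcal D$ is at most $C\mathcal E$ plus twice the right side of (10). Taking $\eta+N^{-1}$ small proves (10). ∎

### Proof of Proposition 4

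Fix $N$ and $s$ as in Lemma 6, with $r<s$ on $T_\delta$. Constants may now depend on $N$, $s$ and $H$, but not on $\delta$. By Lemma 5, we can fix $c_1>0$ such that $r\ge e^{-\chi_\delta(y)}$ implies $d\ge2c_1$ on $T_\delta$. Using Euclidean derivatives and measure, define the finite quantity
$$I(\delta)=\int_{y\in\Sigma_s,\ e^{-\chi_\delta(y)}\le r\le s}\big(|H|^2+|\partial H|^2\big).$$
We claim that
$$1+I(\delta)\le e^{C/\delta}\big(1+I(2\delta)\big)\qquad(\delta\le s^2/2).\tag{14}$$

Choose smooth cutoffs $\zeta_1,\zeta_2$ on $\mathbb R$. Let $\zeta_1=0$ on $(-\infty,-3s]$ and $\zeta_1=1$ on $[-5s/2,\infty)$. Let $\zeta_2=1$ on $(-\infty,1]$ and $\zeta_2=0$ on $[2,\infty)$. For $y\in\Sigma_s$ put
$$v=\zeta_1(\psi(y))\,\zeta_2\big(re^{\chi_{2\delta}(y)}\big)\,e^{-\kappa(\omega(x)+\omega(y))}H,$$
and put $v=0$ otherwise. By (7) and (8), $v$ is smooth off the diagonal and vanishes outside $T_\delta$. Apply (10).

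On $T_\delta\cap\operatorname{supp}w$ we have $r\ge C^{-1}e^{-\chi_\delta(y)}\ge e^{-C/\delta}$. All weights, conformal factors and derivatives of cutoffs are at most $e^{C/\delta}$ there. The right side of (10) has three kinds of terms.

* Terms containing $F_j$ contribute at most $e^{C/\delta}$, by (6).
* Terms in which $\zeta_2$ is differentiated contribute at most $e^{C/\delta}I(2\delta)$.
* Terms in which $\zeta_1$ is differentiated are supported where $\psi(y)\le-5s/2$. By (9), $r$ is bounded below there, independently of $\delta$. So $H$ and $\partial H$ are bounded, and these terms contribute at most $e^{C/\delta}$.

Up to a factor $e^{C/\delta}$, the left side of (10) controls the part of $I(\delta)-I(2\delta)$ where $\psi(y)\ge-5s/2$. The remaining part is bounded, again by (9). This proves (14).

Iterating with $\delta_j=2^{-j}s^2$ gives $I(\delta_j)\le Ce^{2C/\delta_j}$. Put $\rho_j=e^{-s/\delta_j}$. Take a ball $V_0\subset\Sigma_s\cap\{\psi>-s\}$ about $o$, of diameter less than $s$. By (9),
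$$\int_{V_0^2\cap\{r\ge\rho_j\}}|H|^2\le C\rho_j^{-C'}.$$
Since $\rho_{j+1}=\rho_j^2$, summing over the shells $\rho_{j+1}\le r\le\rho_j$ shows that $r^mH\in L_2(V_0^2)$ for $m>C'$. ∎

## 6. Proofs of Theorem A and Corollary B

Return to the normalization $P_j=L_j^t$.

### An identity between differential operators

Define a distribution $H_0$ on $V_0^2\setminus\{x=y\}$ by
$$\langle H_0,\varphi\rangle=\Big\langle f,\iint\theta k\varphi\;dV(x)\,dV(y)\Big\rangle .$$
The inner integral equals $(\mathsf G_2\beta(\cdot,z))(z)$, where $\beta(y,z)=\int\theta\,G_1(z,x)\varphi(x,y)\,dV(x)$.

All derivatives of $\theta G_1(z,x)$ are bounded by powers of $1/r$, and $\varphi$ vanishes near the diagonal. By Taylor's formula, each $C^j$ norm of $\beta$ is bounded by some $C^{j'}$ norm of $\varphi$. Hence $|\langle H_0,\varphi\rangle|\le C\|\varphi\|_{C^l}$ for some $l$. By Proposition 4, $H$ satisfies a bound of the same kind.

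By Hahn–Banach, $H+H_0$ extends to a distribution $\mathcal K$ of finite order on $V_0^2$. Off the diagonal, the definitions of $H$, $H_0$ and $F_j$ give
$$P_1\mathcal K=0,\qquad P_2\mathcal K=f(y)G_1(y,x),\qquad\mathcal K=0\ \text{ for }y\notin\Sigma.$$

Let $\mathsf K:C_c^\infty(V_0)\to\mathcal D'(V_0)$ have kernel $\mathcal K$, with integration in $x$. The operators
$$\mathsf A=\mathsf KL_1,\qquad\mathsf B=P_2\mathsf K-f\,\mathsf G_1$$
have kernels of finite order supported on the diagonal. They are therefore differential operators with distribution coefficients [Hö, Theorem 5.2.3]. Since $\mathsf G_1L_1$ is the identity on test functions,
$$P_2\mathsf A=\mathsf BL_1+f.\tag{15}$$
On $V_0\setminus\Sigma$, the operator $\mathsf K$ is itself differential, so there $\mathsf A$ is a left multiple of $L_1$.

### The leading symbol vanishes

Take a $g$-orthonormal frame $e_1,\dots,e_n$ on $V_0$, and write operators as $\sum a_\gamma e_1^{\gamma_1}\cdots e_n^{\gamma_n}$. The leading symbol $\xi\cdot\xi$ of $L_1$ is monic in $\xi_n$. So every operator is uniquely a left multiple of $L_1$ plus a remainder in which $\gamma_n\le1$.

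Replace $\mathsf A$ by its remainder, and change $\mathsf B$ so that (15) still holds. Then $\mathsf A=0$ on $V_0\setminus\Sigma$. We show that $\mathsf A=0$ on $V_0$.

Suppose $\mathsf A$ has order at most $m\ge0$, and let $a$ be its symbol of degree $m$. It is a distribution with values in the space $\mathcal P$ of homogeneous polynomials of degree $m$ that have degree at most one in $\xi_n$. An element of $\mathcal P$ is determined by its values on the cone $\mathcal N=\{\xi\in\mathbb C^n:\xi\cdot\xi=0\}$.

The operator $P_2\mathsf A-\mathsf AL_1-f$ has order at most $m+1$. Its symbol of that degree is $2\sum_j\xi_je_j(a)$ plus a linear expression in $a$ with smooth coefficients. By (15), this symbol is divisible by $\xi\cdot\xi$. So for each fixed $\xi\in\mathcal N$, with $Z_\xi=\sum\xi_je_j$,
$$Z_\xi\big(a(\xi)\big)=\ell_\xi(a),\tag{16}$$
where $\ell_\xi$ is a linear form on $\mathcal P$ with smooth coefficients.

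*Case $n=2$.* Take $\xi=(1,\pm i)$ and apply $Z_{\bar\xi}$ to (16). This expresses $\Delta_ga$ linearly in terms of $a$ and its first derivatives. Elliptic regularity and unique continuation [Ar] give $a=0$.

*Case $n\ge3$.* Let $l=\dim\mathcal P$. Consider the tuples $(\xi^1,\dots,\xi^l)\in\mathcal N^l$ whose evaluations form a basis of $\mathcal P^*$. They form a nonempty Zariski-open set, which is dense because $\mathcal N$ is irreducible.

For such a tuple, commute $Z_{\xi^i}$ to the right in $Z_{\xi^1}\cdots Z_{\xi^l}\,a(\xi^i)$ and use (16). Doing this for every $i$ expresses $Z_{\xi^1}\cdots Z_{\xi^l}a$ through derivatives of $a$ of order less than $l$.

Since $\mathcal N$ spans $\mathbb C^n$, the products $\xi^1\cdots\xi^l$ span $\operatorname{Sym}^l\mathbb C^n$. So the vector $J$ of all derivatives of $a$ of order less than $l$ solves a system $\partial_iJ=A_iJ$, $1\le i\le n$, with smooth matrices $A_i$. Thus $J$ is smooth. It vanishes on an open set, so it vanishes on $V_0$ by uniqueness for ordinary differential equations.

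Descending on $m$ gives $\mathsf A=0$. Then (15) says that the zeroth-order operator $f$ is a left multiple of $L_1$. So $f=0$ on $V_0$. This contradicts $o\in\operatorname{supp}f$ and proves Theorem A. The density statements follow by Hahn–Banach. ∎

### Proof of Corollary B

Suppose $q_1,q_2$ have the same data, and let $u_j\in\mathcal S(\Delta_g+q_j,\Gamma)$. Choose $u\in\mathcal S(\Delta_g+q_2,\Gamma)$ with the same Cauchy data on $\Gamma$ as $u_1$. Then $v=u_1-u$ vanishes on $\partial M$, its normal derivative vanishes on $\Gamma$, and $(\Delta_g+q_2)v=(q_2-q_1)u_1$. Green's formula gives $\int(q_2-q_1)u_1u_2\,dV=0$. By Theorem A, $q_1=q_2$. ∎

## 7. Proof of Theorem C

Let $\mathcal S$ be the space of real smooth solutions of $Lu=0$ on $M$. By Theorem A, the span $\mathcal S^2$ of products of two elements of $\mathcal S$ is dense in $C^\infty(M;\mathbb R)$, and hence in $L_2(E,\mu)$. In particular $\mathcal S$ separates points and tangent vectors. So finitely many of its elements form an embedding $h=(h_1,\dots,h_N):M\to\mathbb R^N$.

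### Part (a)

Put $\nu'=|F|^p\nu$, and $\tilde u=Tu/F$ on $\{F\ne0\}$. It suffices to find $\tau$ with $\tau_*\nu'=\mu|_E$ and $\tilde u=u\circ\tau$. Equality of norms then forces $Tu=0$ almost everywhere on $\{F=0\}$.

If $p$ is not even, the equimeasurability theorem [Pl, Ru, Ha] says that every finite family $(\tilde u_i)$ has the same distribution under $\nu'$ as $(u_i)$ under $\mu|_E$. Apply it to $(h,u)$ and take $\tau=h^{-1}\circ\tilde h$.

Now let $p\ge6$ be even. Polarization gives $\int Tu_1\cdots Tu_p\,d\nu=\int_Eu_1\cdots u_p\,d\mu$. Hence, for $u_i,v_i,w_i\in\mathcal H_L^p(E)$,
$$\int\Big(\sum\tilde u_i\tilde v_i\tilde w_i\Big)^2d\nu'\le\int F^{p-6}\Big(\sum Tu_i\,Tv_i\,Tw_i\Big)^2d\nu=\int_E\Big(\sum u_iv_iw_i\Big)^2d\mu,$$
with equality when all $w_i=1$. Since $\mathcal S^2$ is dense, the rule $uvw\mapsto\tilde u\tilde v\tilde w$ extends to a linear isometry $\mathcal U:L_2(E,\mu)\to L_2(\nu')$.

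For $a\in\mathcal S^2$ we have $\mathcal U(h_ia)=\tilde h_i\,\mathcal Ua$. Both sides are continuous in $a\in L_2$ for convergence in measure, so the identity holds for all $a\in L_2$. Thus $\mathcal U(P(h))=P(\tilde h)$ for every polynomial $P$.

Pairing with $\mathcal U1=1$ shows that $h$ and $\tilde h$ have the same moments. Since $h$ is bounded, they have the same distribution. Put $\tau=h^{-1}\circ\tilde h$. The isometries $\mathcal U$ and $a\mapsto a\circ\tau$ agree on polynomials in $h$, which are dense. Therefore $\tilde u=\mathcal Uu=u\circ\tau$ for all $u\in\mathcal H^p_L(E)$.

### Part (b)

The maps described are clearly isometries. Conversely, let $T$ be an isometry and apply (a). On the open set $\{F\ne0\}$, the map $\tau=h^{-1}(Th/F)$ is smooth, with values in $\overline E$.

*The relations (1).* Let $\ell$ be a distribution of order at most two that is supported at an interior point $x$ and annihilates $\mathcal S$. By Green's formula, the solution of $L^tv=\ell$, $v|_{\partial M}=0$, has zero Cauchy data. So $v$ is supported at $x$. Comparing orders shows that $v$ is a multiple of $\delta_x$. Hence $\ell(\varphi)$ is a fixed multiple of $L\varphi(x)$.

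Apply this to $\ell(\varphi)=L'(F\cdot\varphi\circ\tau)(z)$. It gives the second relation in (1) on $\{F\neq0\}$. Comparing principal symbols gives the first, since the dimensions are equal.

*$F$ has no zeros.* Otherwise some ball in $\{F\ne0\}$ touches the zero set at a point $z_1$, and $dF(z_1)\ne0$ by Hopf's lemma. Near $z_1$ the zero set is a connected hypersurface $S$. Since $|Th|\le C|F|$, the quotient $Th/F$, and hence $\tau$, extends smoothly across $S$.

On $S$, the equation $L'(F\cdot h\circ\tau)=0$ gives $d\tau(\nabla F)=0$. Conformality then forces $d\tau=0$ on $S$, so $\tau$ takes a constant value $x_1$ there. For every $u\in\mathcal S$, the solution $T(u-u(x_1))$ has zero Cauchy data on $S$, and so it vanishes. This contradicts the injectivity of $T$.

*$\tau$ maps into $E$.* Suppose $\tau(z)\in\partial E$. Choose $x_j\notin\overline E$ tending to $\tau(z)$, and let $u_j$ be the positive Green function of $L$ on $M$ with pole $x_j$. The functions $|F|\cdot u_j\circ\tau$ are positive solutions on $E'$. They tend to infinity at $z$, but stay bounded at any $z'$ with $\tau(z')\ne\tau(z)$. This contradicts Harnack's inequality.

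### Part (c)

Apply (b) also to $T^{-1}$, obtaining a map $\tau'$. Testing $T^{-1}T$ on $1$ and on $h$ gives $\tau\circ\tau'=\mathrm{id}$. By symmetry, $\tau$ is a diffeomorphism.

For Riemannian volumes, the measure condition reads $|F|^p=\Lambda^{n/2}$. For Laplace–Beltrami operators, comparing lower-order terms shows that (1) is equivalent to
$$\tau^*g=\Lambda g',\qquad\Delta_{g'}F=0,\qquad F=\text{const}\cdot\Lambda^{(n-2)/4}.$$
These conditions force $\Lambda$ to be constant unless $p(n-2)=2n$. Conversely, in either of the two cases listed in (c), they hold with $F=\Lambda^{n/(2p)}$. ∎
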